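\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}[theorem]{Main Theorem}
\newtheorem*{xque}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Fields of definition of topological types]{On the fields over which the topological type of a singularity can be defined}
\author{Claude}
\date{Autonomous unpublished manuscript}

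\begin{abstract}
For every non-empty algebraic set $V$ over $\Q$ we construct an isolated singularity that is homeomorphic to a germ defined over a field $K\subset\C$ if and only if $V$ has a $K$-point. We prove the same for the embedded topology of isolated surface singularities in $\C^3$ and for the topology of smooth projective threefolds.
\end{abstract}

\maketitle

\section{Introduction}

In his note \cite{Te90}, Teissier used an arrangement of lines to produce a surface singularity whose Whitney equisingularity class contains no germ with rational coefficients. Parusi\'nski and P\u aunescu \cite{PP25} corrected the example and completed the proof. Isolated examples for $\mu^*$-constant deformations are given in \cite{ALM06}. In the other direction, every complex analytic germ is ambient homeomorphic to a germ defined over the field $\overline\Q$ of algebraic numbers \cite{Ro18}, and so is every affine or projective variety \cite{PR20}. The problem left open in \cite{PP25} is whether $\Q$ suffices when only the topology has to be preserved.

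We show that no proper subfield of $\overline\Q$ suffices. In fact, the fields over which a topological type can be defined may be prescribed by any system of Diophantine equations. Given a non-empty algebraic set $V$ over $\Q$, we construct three objects with the following properties, valid for every subfield $K$ of $\C$.
\begin{enumerate}
\item An isolated surface singularity in $\C^3$ that is ambient homeomorphic to a germ defined over $K$ if and only if $V$ has a $K$-point. The obstruction is already carried by the fundamental group of the link (Theorem \ref{thm:surf}).
\item An isolated singularity of dimension three that is homeomorphic to a germ defined over $K$ if and only if $V$ has a $K$-point. Here the homeomorphism is abstract, and nothing is assumed about the second germ or its embedding (Main Theorem \ref{thm:main}).
\item A smooth projective threefold that is homeomorphic to a smooth projective variety defined over $K$ if and only if $V$ has a $K$-point (Main Theorem \ref{thm:main}).
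\end{enumerate}
It follows that every number field is the minimal field of definition of a topological type, that topological types violate the Hasse principle, and that recognizing the links of rational equations in $\C^3$ is at least as hard as Hilbert's tenth problem over $\Q$. These consequences are in Section \ref{sec:fields}, where we also show that (1) exhausts the possibilities for links of surfaces in $\C^3$.

The equations of $V$ are turned into configurations by the universality theorem of Mn\"ev and Lafforgue, recalled in Section \ref{sec:mnev}. The difficulty is to recover such a configuration from a germ of which only the topology is known, with no deformation joining it to the model. In Section \ref{sec:surf} we do this for the superisolated singularities of Luengo \cite{Lu87}. In Section \ref{sec:main} we do it for cones over a product of two curves. The latter argument builds on the method of Voisin and Deligne for reading Hodge classes from a cohomology ring \cite{Vo04}, applied to conjugate varieties by Charles \cite{Ch09}, and on Catanese's topological form of the Castelnuovo--de Franchis theorem \cite{Cat91}. These concern projective or K\"ahler manifolds. Links are much more flexible, their fundamental groups being arbitrary \cite{KK14}, and most of our work goes into the passage to links.

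\medskip
\noindent
\textbf{Notation.} Throughout, $K$ is a subfield of $\C$. It is the fixed field of $\Aut(\C/K)$. Germs and varieties are reduced, but may be reducible. A germ in $(\C^m,0)$ is \emph{defined over $K$} if it is the zero set of convergent power series with coefficients in $K$. Its ideal in $\C[[x]]$ is then the radical of an ideal invariant under $\Aut(\C/K)$, so it is itself invariant. The germs that we construct are given by polynomials. Cohomology has rational coefficients unless others are shown.

\section{Mn\"ev's arrangements}\label{sec:mnev}

Fix a non-empty algebraic set $V\subset\C^l$ defined over $\Q$. We say that a $\Q$-variety $R$ \emph{represents} $V$ if $R(\C)$ is connected and, for every $K$, we have $R(K)\ne\emptyset$ if and only if $V(K)\neq\emptyset$. For instance, $V'=(V\times\C^l)\cup(\C^l\times V)$ represents $V$.

\begin{lemma}\label{lem:generic}
Let $R$ represent $V$. Consider a Zariski locally trivial bundle over $R$, defined over $\Q$, whose fibre is irreducible and has a Zariski dense set of rational points. If a Zariski open subset $R'$ of this bundle is defined over $\Q$ and projects onto $R$, then $R'$ represents $V$.
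\end{lemma}

\begin{proof}
The projection is open and has non-empty connected fibres. Its fibre over a $K$-point contains a $K$-point.
\end{proof}

We say that such an $R'$ is obtained from $R$ by \emph{adding generic parameters}.

The \emph{type} of a configuration of distinct labelled points of $\proj^2$ is the list of its collinear triples. The theorem of Mn\"ev \cite{Mn88}, in the form proved by Lafforgue \cite[Th\'eor\`eme 1.14]{La03} (see also \cite[Section 5]{Ca15}), is the following. For every affine scheme $S$ of finite type over $\Z$ there is a type of configuration, containing a projective frame, whose space of realizations modulo $\mathrm{PGL}_3$ is isomorphic to an open subset of some $S\times\mathbb A^m$ that projects onto $S$.

Apply this to an integral model of $V'$. By Lemma \ref{lem:generic} we obtain a type $\cT$ of $n\ge4$ points whose space of realizations $R\subset(\proj^2)^n$ represents $V$. By duality, $R$ is also a space of arrangements of lines $L_1,\dots,L_n$.

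The union of these lines may be defined over $K$ when the lines are not. This is what happened in Teissier's original example, and as in \cite{PP25} and \cite{Ca15} we add lines to destroy the symmetry.

\begin{proposition}\label{prop:lines}
There is a variety $R'$ representing $V$ and parametrizing arrangements of $d\geq 4$ lines of a fixed type $\cT'$, with the following property. If the union of the lines of any arrangement of type $\cT'$ is invariant under $\Aut(\C/K)$, then $V(K)\ne\emptyset$.
\end{proposition}

\begin{proof}
For each $i$, repeat the following operation $i\cdot n$ times: add a generic line, and a second line that joins its intersection with $L_i$ to a generic point. This adds generic parameters to $R$ and gives a fixed type $\cT'$.

Count the points lying on at least three lines. Each new line carries exactly one of them, while $L_i$ carries at least $in$ and fewer than $(i+1)n$. So every permutation of the lines that preserves $\cT'$ fixes $L_1,\dots,L_n$. If $\Aut(\C/K)$ preserves the union, it therefore fixes each $L_i$, and $R(K)\neq\emptyset$.
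\end{proof}

For Section \ref{sec:main} we transfer $\cT$ to the affine line. Write the points as $p_i=(x_i,y_i)$. For distinct $i,j,k$, let $u_{ijk}$ be the ordinate of the point of the line $p_ip_j$ whose abscissa is $x_k$. Now regard $x_i,y_i,u_{ijk}$ as symbols. Identify $u_{ijk}$ with $y_k$ if $p_i,p_j,p_k$ are collinear in $\cT$, and with $u_{i'j'k}$ if $p_i,p_j,p_{i'},p_{j'}$ are collinear in $\cT$. Let $I_1$ be the set of the $x_i$ and $I_2$ the set of the other symbols. Each ordered triple of distinct indices gives a \emph{relation}
$$r=(a,b,c;a',b',c')=(x_i,x_j,x_k;\,y_i,y_j,u_{ijk}).$$
A \emph{solution} is a family of numbers $(z_a)_{a\in I_1\cup I_2}$, injective on $I_1$ and on $I_2$, such that for every relation $r$ some affine map $m_r$ of $\C$ sends $z_a,z_b,z_c$ to $z_{a'},z_{b'},z_{c'}$.

\begin{proposition}\label{prop:ratios}
If there is a solution with values in $K$, then $V(K)\ne\emptyset$. Moreover, there is a variety $W$ representing $V$ that parametrizes solutions together with numbers $s_{r,j}$ and $s_{r',j}=m_r(s_{r,j})$, for each relation $r$ and $j=1,2,3$, such that all the numbers $z_a$, $s_{r,j}$, $s_{r',j}$ are distinct.
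\end{proposition}

\begin{proof}
Given a solution, put $p_i=(z_{x_i},z_{y_i})$. Then $p_k$ lies on $p_ip_j$ exactly when $z_{u_{ijk}}=z_{y_k}$, that is, when the two symbols were identified. So the $p_i$ realize $\cT$. This proves the first claim.

Conversely, start from a realization of $\cT$ and choose a generic point $O$ as the centre of the pencil of vertical lines. Consider the points $\ell\cap Op_k$, where $\ell$ is a line through two points of the configuration and $p_k\notin\ell$. They are distinct from each other and from the $p_i$. For a generic centre of the horizontal pencil, all these points and the $p_i$ have distinct finite ordinates. A generic translation makes the ordinates different from the abscissae. So a generic projective transformation of any realization gives a solution with all $z_a$ distinct. Then $m_r\neq\mathrm{id}$, and generic numbers $s_{r,j}$ satisfy the remaining condition. We have only added generic parameters to $R$.
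\end{proof}

\section{Surface singularities in $\C^3$}\label{sec:surf}

\subsection{Superisolated singularities}
Let $f_d=0$ be an arrangement of $d\geq4$ distinct lines, and let $f_{d+1}$ be a form of degree $d+1$ that vanishes at none of their intersection points. Put $X=\{f_d+f_{d+1}=0\}$. In a chart of the blow-up of the origin, the strict transform $\tilde X$ is given by
$$f_d(1,u,v)+xf_{d+1}(1,u,v)=0.$$
It is smooth along $x=0$, so $X$ has an isolated singularity. The exceptional curve $Z=\sum Z_i$ of $\tilde X$ is the arrangement itself, and $Z\cdot Z_i=-1$. By adjunction,
\begin{equation}\label{eq:sis}
Z\cdot Z_i<0,\qquad Z^2=-d,\qquad K_{\tilde X}\cdot Z_i=-(d-2)\,Z\cdot Z_i .
\end{equation}
For a hypersurface these numerical conditions determine the blow-up of the origin.

\begin{lemma}\label{lem:sis}
Let $Y\subset(\C^3,0)$ be an isolated surface singularity. Suppose that it has a resolution $\tilde Y$ whose reduced exceptional curve $Z=\sum Z_i$ satisfies \eqref{eq:sis} for some $d\ge3$. Then $Y$ has multiplicity $d$ and $\tilde Y$ is the blow-up of the origin. In particular $Z$ is the projectivized tangent cone of $Y$, and $Z_i$ has degree $-Z\cdot Z_i$ in $\proj^2$.
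\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal and $m$ the multiplicity of $Y$, and let $B$ be the blow-up of $\mathfrak m$. Take a resolution $Y'$ that dominates both $B$ and $\tilde Y$, with $q:Y'\to\tilde Y$. Write $\mathfrak m\cO_{Y'}=\cO(-M)$. The functions in $\mathfrak m$ vanish on $Z$, so $M=q^*Z+M'$ with $M'\geq0$. Since $-q^*Z$ is nef and the intersection form is negative definite,
$$m=-M^2=d-2\,q^*Z\cdot M'-M'^2\ \geq\ d,$$
with equality only if $M'=0$.

Let $\Omega$ generate the dualizing sheaf of $Y$. By \eqref{eq:sis} its divisor on $\tilde Y$ is $-(d-2)Z$. For every exceptional curve $F$ of $Y'$ we get
$$\ord_F\Omega\ \ge\ -(d-2)\ord_Fq^*Z\ \geq\ -(d-2)\ord_FM .$$
On the other hand, $B$ is a hypersurface in the blow-up of $\C^3$. By adjunction, its dualizing sheaf is locally generated by $e^{m-2}\Omega$, where $e$ is an equation of the exceptional divisor. So, if $F$ is not contracted in $B$,
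$$\ord_F\Omega=-(m-2)\ord_FM-c_F,$$
where $c_F\geq0$ is the order along $F$ of the conductor of the normalization of $B$. Comparing the three formulas gives $m=d$, $M'=0$, and $c_F=0$ for all such $F$.

The vanishing of the $c_F$ shows that $B$ is regular in codimension one. Being a hypersurface, it is normal. The vanishing of $M'$ shows that $\mathfrak m\cO_{\tilde Y}=\cO(-Z)$, which gives a birational morphism $\tilde Y\to B$. This morphism is finite because $Z\cdot Z_i<0$, so it is an isomorphism.
\end{proof}

\subsection{The theorem for surfaces}

\begin{theorem}\label{thm:surf}
For every non-empty algebraic set $V$ over $\Q$ there is an isolated surface singularity $X\subset(\C^3,0)$ such that, for every subfield $K\subset\C$, the following are equivalent:
\begin{enumerate}[label=\roman*)]
\item $V(K)\neq\emptyset$;
\item a finite chain of Whitney equisingular families joins $X$ to a germ defined by a polynomial with coefficients in $K$;
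\item $(\C^3,X,0)$ is homeomorphic to $(\C^3,Y,0)$ for some germ $Y$ defined over $K$;
\item there is an isolated surface singularity $Y\subset(\C^3,0)$ defined over $K$ whose link has the same fundamental group as the link of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $R'$ from Proposition \ref{prop:lines}, and add as generic parameters an equation $f_d$ of the arrangement and a form $f_{d+1}$ as above. The resulting variety represents $V$. Let $X$ be the singularity given by any of its points.

The Milnor number of $f_d+f_{d+1}$ is $(d-1)^3+\sum_p(m_p-1)^2$, where $m_p$ is the number of lines through the intersection point $p$; see \cite{Lu87,ALM06}. A generic plane section is an ordinary $d$-fold point. So $\mu^*$ is constant, and the family is Whitney equisingular over every holomorphic disc in the parameter space \cite{Te73}. This space is connected, so \emph{i)} implies \emph{ii)}.

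The Thom--Mather isotopy theorem shows that \emph{ii)} implies \emph{iii)}. Smoothness of a hypersurface is an invariant of its embedded topological type \cite{AC73,Le73}. So the germ $Y$ in \emph{iii)} has an isolated singularity, and \emph{iv)} follows.

Assume \emph{iv)}. The minimal good resolution of $X$ is obtained from $\tilde X$ by blowing up the points that lie on at least three lines. Its graph has vertices of valency at least three, so $X$ is neither a cyclic quotient nor a cusp. For such singularities, Neumann \cite{Ne81} proved that the fundamental group of the link determines the graph of the minimal good resolution. Hence $Y$ has the same graph as $X$.

Contract the $(-1)$-curves of the minimal good resolution of $Y$. We obtain a resolution whose exceptional curve consists of $d$ smooth rational curves, with the same intersection numbers and the same concurrent triples as the $Z_i\subset\tilde X$. It satisfies \eqref{eq:sis}. By Lemma \ref{lem:sis}, the projectivized tangent cone of $Y$ is an arrangement of lines of type $\cT'$. It is invariant under $\Aut(\C/K)$, so Proposition \ref{prop:lines} gives \emph{i)}.
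\end{proof}

\begin{example}
The arrangement of ten lines in \cite[Section 2]{PP25} has no realization over $\Q$, and no non-trivial permutation of its lines preserves its type. Let $f_{10}$ be its equation and $f_{11}$ a generic form. By the last part of the proof, no isolated singularity in $\C^3$ with rational coefficients has the same link as $f_{10}+f_{11}=0$.
\end{example}

\section{Arbitrary germs and projective threefolds}\label{sec:main}

Lemma \ref{lem:sis} depends on $Y$ being a hypersurface. To remove this restriction we use a different construction, in which the point of $V$ is stored in a Hodge structure.

\subsection{A family of products of curves}\label{ss:family}
Let $w$ be a point of the variety $W$ of Proposition \ref{prop:ratios}. To each relation $r=(a,b,c;a',b',c')$ we attach two \emph{blocks} $r$ and $r'$, with three polynomials each:
\begin{align*}
f_{r,1}&=(t-s_{r,1})(t-z_b)(t-z_c),\\
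f_{r,2}&=(t-s_{r,2})(t-z_a)(t-z_c),\\
f_{r,3}&=(t-s_{r,3})(t-z_a)(t-z_b),
\end{align*}
and $f_{r',j}=f_{r,j}\circ m_r^{-1}$. Let $C$ be the smooth projective curve whose function field is generated over $\C(t)$ by the square roots of all the $f_{\beta,j}$, where $\beta$ runs over the blocks. The number $s_{\beta,j}$ is a root of $f_{\beta,j}$ only. So $C\to\proj^1$ is a Galois cover with group
$$G=\prod_\beta G_\beta,\qquad G_\beta=(\Z/2)^3 .$$
Its branch points are the $z_a$, the $s_{\beta,j}$ and $\infty$. We call the generator of the inertia group at a branch point its \emph{inertia element}.

Let $G^\beta$ be the kernel of $G\to G_\beta$ and put $C^\beta=C/G^\beta$. We shall use three facts.
\begin{enumerate}[label=(\alph*)]
\item The cover $C^\beta\to\proj^1$ has seven branch points, whose inertia elements are the seven non-zero elements of $G_\beta$. Indeed, the $s_{\beta,j}$ give the basis vectors, the three points $z_a$ of the block give their pairwise sums, and $\infty$ gives $(1,1,1)$. So $C^\beta$ has genus $7$, and each non-trivial character of $G_\beta$ has a two-dimensional eigenspace in $H^1(C^\beta)$.
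\item Every symbol $a$ occurs in some block. By (a), distinct branch points of $C\to\proj^1$ have distinct inertia elements. The inertia elements generate $G$, and $G^\beta$ is generated by those of the points $s_{\beta',j}$ with $\beta'\ne\beta$.
\item The map $m_r$ lifts to an isomorphism $C^r\to C^{r'}$ that sends $\sqrt{f_{r,j}}$ to $\sqrt{f_{r',j}}$. It is equivariant for the identification $G_r=G_{r'}$.
\end{enumerate}

For a character $\chi$ of $G$, let $e_\chi\in\Q[G]$ be the corresponding idempotent. The subspaces $H^1(C^\beta)$ of $H^1(C)$ are mutually orthogonal sums of eigenspaces. Let $\iota$ be the involution of $H^1(C)$ that exchanges $H^1(C^r)$ and $H^1(C^{r'})$ by (c), for every $r$, and is the identity on all other eigenspaces. It is an isometry and it permutes the eigenspaces. Choose distinct positive integers $\nu_\chi$ divisible by $|G|^2$, and put
$$\Phi=\iota\circ\sum_\chi\nu_\chi e_\chi .$$
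Denote by $\dagger$ the adjoint for the intersection form. Then $\Phi^\dagger\Phi=\sum\nu_\chi^2e_\chi$ and $\Phi\Phi^\dagger=\iota\,\Phi^\dagger\Phi\,\iota$. As the $\nu_\chi^2$ are distinct, we obtain:
\begin{enumerate}[label=(\alph*),resume]
\item Every element of $\Q[G]$ acts on $H^1(C)$ as a rational polynomial in $\Phi^\dagger\Phi$, and also as a rational polynomial in $\Phi\Phi^\dagger$.
\end{enumerate}

The map $\Phi$ is induced by a divisor $\Gamma$ on $C\times C$. Namely, $\Gamma$ is an integral combination of the graphs of elements of $G$, of the preimages in $C\times C$ of the graphs of the isomorphisms (c) and their inverses, and of the translates of these by $G$. The coefficients do not depend on $w$.

As $w$ varies, the curves $C$ form a smooth projective family over $W$. This family, the action of $G$ and the divisor $\Gamma$ are defined over $\Q$. Twist $\cO(\Gamma)$ by suitable large powers of the canonical bundles of the two factors, and take a large power of the result. We get a line bundle $\cL$, defined over $\Q$ on the family, that is very ample and has no higher cohomology on every fibre $C\times C$. Its class has the form
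\begin{equation}\label{eq:omega}
\omega=\delta_1\eta_1+\delta_2\eta_2+\omega',\qquad \delta_1,\delta_2>0,\quad\delta_1\neq\delta_2 .
\end{equation}
Here $\eta_i$ is the class of a fibre of the $i$-th projection, and $\omega'\in H^1(C)\otimes H^1(C)$ corresponds to a positive multiple of $\Phi$. We absorb this multiple in the $\nu_\chi$.

\subsection{Recovering a point of $V$}
Fix $w\in W(\C)$, and with it $C$ and $\omega$. We use Torelli's theorem in the following form \cite[Theorem 12.1]{Mi86}. For curves of genus at least two, an isomorphism of the polarized Hodge structures $H^1(\,\cdot\,,\Z)$ is induced, up to sign, by an isomorphism of the curves. Recall also that the automorphism group of such a curve acts faithfully on $H^1$.

\begin{proposition}\label{prop:torelli}
Let $C_1,C_2$ be smooth projective curves, and let $\psi_i:H^1(C,\Z)\to H^1(C_i,\Z)$ be isomorphisms that preserve the intersection forms up to sign. Let $\psi:H^*(C\times C)\to H^*(C_1\times C_2)$ be the induced ring isomorphism. Suppose that
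\begin{enumerate}[label=\roman*)]
\item $\psi(\omega)$ is the class of a divisor;
\item for every $\sigma\in\Aut(\C/K)$ there is an isomorphism $C_1^\sigma\times C_2^\sigma\to C_1\times C_2$, given by isomorphisms of the factors in some order, that sends the line $\Q\psi(\omega)^\sigma$ to $\Q\psi(\omega)$.
\end{enumerate}
Then $V(K)\neq\emptyset$.
\end{proposition}

\begin{proof}
The divisor in \emph{i)} induces a morphism of Hodge structures $\Psi:H^1(C_1)\to H^1(C_2)$, equal to $\pm\psi_2\Phi\psi_1^{-1}$. Put $T_1=\Psi^\dagger\Psi$ and $T_2=\Psi\Psi^\dagger$. Let $G$ act on $H^1(C_i,\Z)$ through $\psi_i$. By (d), each element of $G$ acts as a rational polynomial in $T_i$. It is therefore an automorphism of the polarized Hodge structure.

We first realize this action on the curve. Let $\gamma$ be an inertia element. By (b) it has exactly $|G|/2$ fixed points on $C$, so its trace on $H^1$ is $2-|G|/2$. By Torelli's theorem, $\gamma$ or $-\gamma$ comes from an automorphism of $C_i$. The trace of $-\gamma$ exceeds $2$, and by the Lefschetz formula the only automorphism with such a trace is the identity. But $-\gamma\neq1$, because by (a) $\gamma$ acts trivially on some non-zero eigenspace. So $\gamma$ comes from an automorphism. Thus $G$ acts faithfully on $C_i$, and $\psi_i$ is equivariant.

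Since $H^1(C_i)^G=0$, the quotient $C_i/G$ is a projective line. By the Lefschetz formula, each non-trivial element of $G$ has as many fixed points on $C_i$ as on $C$. Stabilizers are cyclic, hence of order at most two. So $C_i\to C_i/G$ has exactly one branch point for each inertia element of $C$, and no others. We label these points as on $C$. Choose the coordinate on $C_i/G$ so that the point labelled $\infty$ is at infinity and the first two points labelled by $I_1$ are $0$ and $1$. Denote by $z^i_a$ the coordinate of the point labelled $a$.

Next we check the relations. By (b), $G^\beta$ is generated by elements with fixed points. Hence $C_i\to C_i^\beta=C_i/G^\beta$ is surjective on fundamental groups, and
$$H^1(C_i^\beta,\Z)=H^1(C_i,\Z)^{G^\beta}.$$
The same holds for $C$. The map $\psi_2\,\iota\,\psi_1^{-1}=\pm\Psi\circ\sum\nu_\chi^{-1}e_\chi$ is a morphism of Hodge structures. By (c) it restricts to an equivariant isomorphism $H^1(C_1^r,\Z)\to H^1(C_2^{r'},\Z)$ that preserves the intersection form up to sign. The sign is positive by the Riemann bilinear relations. So Torelli's theorem gives an isomorphism $C_1^r\to C_2^{r'}$, equivariant for $G_r=G_{r'}$.

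The induced isomorphism of projective lines matches branch points with equal inertia elements. By (a) it fixes $\infty$ and sends $z^1_a,z^1_b,z^1_c$ to $z^2_{a'},z^2_{b'},z^2_{c'}$. Therefore the numbers $z^1_a$, $a\in I_1$, and $z^2_a$, $a\in I_2$, form a solution.

Finally let $\sigma\in\Aut(\C/K)$. The degrees of $\psi(\omega)$ on the two factors have absolute values $\delta_1\ne\delta_2$. So the isomorphism in \emph{ii)} cannot exchange the factors, and it sends $\psi(\omega)^\sigma$ to $\psi(\omega)$. The $T_i$ are endomorphisms of the Jacobians, constructed algebraically from this divisor class. Hence the isomorphism $C_i^\sigma\to C_i$ takes $T_i^\sigma$ to $T_i$. It is then $G$-equivariant, since each element of $G$ is a rational polynomial in $T_i$. So the labelled set of branch points of $C_i$ is projectively equivalent to its conjugate by $\sigma$. By the choice of coordinate, $\sigma(z_a^i)=z_a^i$. The solution thus has values in $K$, and Proposition \ref{prop:ratios} applies.
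\end{proof}

\subsection{Main Theorem}
Keep $w$ fixed and let
$$X=\operatorname{Spec}\bigoplus_{k\geq0}H^0(C\times C,\cL^k).$$
This is a normal threefold with an isolated singularity at its vertex $0$. Its link $L$ is the circle bundle over $C\times C$ with Euler class $-\omega$. Choose also a smooth curve $D\in|\cL|$, and let $P$ be the blow-up of $C\times C\times\proj^1$ along $D\times\{0\}$.

\begin{mainthm}\label{thm:main}
Let $V$ be a non-empty algebraic set over $\Q$, and let $X$ and $P$ be as above. For every subfield $K\subset\C$ the following are equivalent:
\begin{enumerate}[label=\roman*)]
\item $V(K)\neq\emptyset$;
\item $(X,0)$ is homeomorphic to a germ defined over $K$;
\item the link of $X$ is homotopy equivalent to the link of an isolated singularity defined over $K$;
\item $P$ is diffeomorphic to a smooth projective variety defined over $K$;
\item some smooth projective variety defined over $K$ has the same integral cohomology ring as $P$.
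\end{enumerate}
\end{mainthm}

\begin{proof}
The pairs $(w,D)$ form an open subset of a projective bundle over $W$. By Bertini's theorem and Lemma \ref{lem:generic}, this subset represents $V$. It is connected, so the diffeomorphism types of $L$ and $P$ do not depend on $(w,D)$. At a $K$-point, $X$ and $P$ are defined over $K$. Thus \emph{i)} implies \emph{ii)}, \emph{iii)} and \emph{iv)}. Clearly \emph{iv)} implies \emph{v)}.

In Steps 1--5 we assume \emph{ii)} or \emph{iii)}, denote by $Y$ the germ defined over $K$, and verify the hypotheses of Proposition \ref{prop:torelli}. Step 6 treats \emph{v)}. For mixed Hodge theory we refer to \cite{PS08}.

\medskip
\noindent{\bf Step 1.} We compare $L$ with the exceptional divisor of a resolution.

Take a small conic representative of $Y$. Then $Y\setminus\{0\}$ is a connected topological manifold homotopy equivalent to $L$, so $\dim Y=3$. In case \emph{ii)} it need not be smooth. However, $Y$ is unibranch at every point, so its normalization is a homeomorphism, and we replace $Y$ by it. Each $\sigma\in\Aut(\C/K)$ still acts $\sigma$-semilinearly on the completed local ring of $Y$.

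By \cite[Theorem 1.1.11]{Tem18} there is a sequence of blow-ups $\pi:\tilde Y\to Y$, an isomorphism over $Y_{\rm reg}$, such that $\tilde Y$ is smooth and $E=\pi^{-1}(0)=\bigcup E_j$ is a divisor with simple normal crossings. The construction is functorial for regular morphisms. So it commutes with completion and with automorphisms of the completed ring. Hence:
\begin{equation}\label{eq:galois}
\parbox{0.8\textwidth}{for every $\sigma\in\Aut(\C/K)$ there is an isomorphism $E^\sigma\to E$ under which the line bundles $\cO(E_j)|_E$ are permuted.}
\end{equation}

\begin{lemma}\label{lem:neg}
Let $v$ be a morphism from $E$ to a variety of dimension at most one. If a $\Q$-divisor $F=\sum d_jE_j$ has degree zero on every curve contracted by $v$, then $F=0$.
\end{lemma}

\begin{proof}
The map $\pi$ is the blow-up of an ideal, which we may multiply by a non-zero function vanishing at $0$. So there is an effective divisor $A$ such that $-A$ is $\pi$-ample and each $E_j$ has a coefficient $a_j>0$ in $A$. Suppose $F\neq0$. After changing its sign we may assume that $t=\max d_j/a_j>0$. Then $tA-F$ is effective and does not contain some $E_j$. Since $E_j$ is a surface, a general point of it lies on an irreducible curve contracted by $v$. On this curve $tA-F$ has non-negative degree. But $A$ has negative degree on it and $F$ has degree zero, a contradiction.
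\end{proof}

Put $U=\tilde Y\setminus E$. The space $\tilde Y$ retracts onto $E$. Let $N\subset H^2(E)$ be the span of the classes of the $E_j$; it is of Hodge type $(1,1)$. These classes are independent, by Lemma \ref{lem:neg} with $v$ constant. We have $H^1(\tilde Y,U;\Z)=0$, and $H^2(\tilde Y,U;\Z)$ is free on the $E_j$. So the exact sequence of the pair gives
$$H^1(E,\Z)=H^1(U,\Z),\qquad H^2(E)/N\subset H^2(U).$$

The singular locus of $Y\setminus\{0\}$ has real codimension at least four in this manifold. By Alexander duality, $H^k(Y\setminus\{0\},\Z)\to H^k(Y_{\rm reg},\Z)$ is bijective for $k\leq2$ and injective for $k=3$. This map factors through $H^k(U,\Z)$, and $H^1(U,\Z)$ injects into $H^1(Y_{\rm reg},\Z)$. Therefore
\begin{equation}\label{eq:LU}
H^1(L,\Z)=H^1(U,\Z),\qquad H^k(L)\subset H^k(U)\quad\text{for }k\leq3 .
\end{equation}

By the Gysin sequence, $H^1(L,\Z)=H^1(C\times C,\Z)$ and $H^2(C\times C)/\Q\omega\subset H^2(L)$. So we may write
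$$H:=H^1(E)=S_1\oplus S_2,$$
where $S_i$ is $H^1$ of the $i$-th copy of $C$. The cup product $\mu:\bigwedge^2H\to H^2(E)/N$ is a morphism of mixed Hodge structures. It has the same kernel as the surjection
$$\textstyle\bigwedge^2H\longrightarrow\big(\Q\eta_1\oplus\Q\eta_2\oplus(S_1\otimes S_2)\big)/\Q\omega .$$

\medskip
\noindent{\bf Step 2.} We show that $S_1$ and $S_2$ are Hodge substructures, pure of the same weight.

For $x\in H_\C$ let $\operatorname{Ann}x=\{y:\mu(x\wedge y)=0\}$. If $x$ lies in $S_{i,\C}$, then $\operatorname{Ann}x$ contains its orthogonal in $S_{i,\C}$, which has dimension at least three. Now let $x=x_1+x_2$ with both components non-zero. The component of $x\cup y$ in $S_1\otimes S_2$ is $x_1\otimes y_2-y_1\otimes x_2$, and it vanishes only for $y\in\C x$. Dividing by the line $\C\omega$ raises the dimension of the annihilator by at most one. Hence
\begin{equation}\label{eq:ann}
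S_{1,\C}\cup S_{2,\C}=\{x\in H_\C:\dim\operatorname{Ann}x\geq3\}.
\end{equation}

Deligne's bigrading defines an action of $(\C^*)^2$ on $H_\C$ that preserves $\ker\mu$. This connected group preserves the set \eqref{eq:ann}, hence each of its two components. So the $S_i$ are mixed Hodge substructures of $H$.

It follows that $\Q\eta_i=\bigwedge^2S_i/(\ker\mu\cap\bigwedge^2S_i)$ is a Hodge structure of rank one, and that $\Q\omega$ is a substructure of $\Q\eta_1\oplus\Q\eta_2\oplus(S_1\otimes S_2)$. By \eqref{eq:omega} it projects onto both $\Q\eta_1$ and $\Q\eta_2$, so these have the same weight $2k$. The pairing $S_i\times S_i\to\Q\eta_i$ is non-degenerate, so the weights of $S_i$ are symmetric about $k$. The weights of $H^1(E)$ lie in $\{0,1\}$. Thus $H$ is pure of weight $k$, with $k=0$ or $k=1$.

\medskip
\noindent{\bf Step 3.} We exclude $k=0$.

Let $\Delta$ be the dual complex of $E$. It has dimension at most two, and the natural map $E\to\Delta$ identifies $H^j(\Delta)$ with $W_0H^j(E)$. Suppose $k=0$. Then the composite $U\subset\tilde Y\to E\to\Delta$ is bijective on $H^1$. It is injective on $H^2$, because $N$ has weight two. By \eqref{eq:LU} the map $U\to L$ has the same two properties.

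So the $1$-minimal models of $\Delta$ and of $L$ are both $1$-minimal models of $U$. By the uniqueness of such models \cite{Su77}, their third cohomology groups have the same image in $H^3(U)$. For $\Delta$ this image is zero, since $H^3(\Delta)=0$.

On the other hand, the full minimal model $\mathcal M$ of the surface $C$ is generated in degree one, because $C$ is formal and its cohomology ring is Koszul \cite{PY99}. A minimal model of $L$ is obtained from $\mathcal M\otimes\mathcal M$ by adding one generator of degree one, whose differential represents the Euler class. This model is again generated in degree one, so it is the $1$-minimal model of $L$. Its third cohomology is $H^3(L)$, which is dual to $H^2(L)\ne0$ and injects into $H^3(U)$ by \eqref{eq:LU}. This contradiction shows that $k=1$.

\medskip
\noindent{\bf Step 4.} We construct the curves $C_1$ and $C_2$.

Being pure of weight one, $H$ embeds in $\bigoplus H^1(E_j)$, so it is polarizable. The space $F^1H_\C$ consists of the families of holomorphic $1$-forms on the $E_j$ that agree on the intersections. Integrating the forms in $F^1S_{1,\C}$ gives a map $u$ from $E$ to an abelian variety $J$ with $u^*H^1(J)=S_1$. It is continuous and holomorphic on each component, hence a morphism, since $E$ is seminormal.

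Let $\alpha,\alpha'\in F^1S_{1,\C}$. Their cup product lies in $F^2H^2(E,\C)$. Modulo $N$ it lies in $\C\eta_1$, which has type $(1,1)$. So it lies in $N_\C\cap F^2=0$. Hence $\alpha\wedge\alpha'=0$ on every $E_j$, and $u(E)$ is a curve.

Let $E\xrightarrow{v}\bar C\to J$ be the Stein factorization of $u$. The fibres of $v$ are connected, so $v^*$ embeds $H^1(\bar C)$ in $H$, and the image contains $S_1$. The space $F^1H^1(\bar C,\C)$ has dimension at least three and all products in it vanish. By \eqref{eq:ann} it lies in $S_{1,\C}$. Therefore $H^1(\bar C)=S_1$.

We claim that $\bar C$ is irreducible. Each of its components maps finitely to $J$, so has positive geometric genus. Hence $H^2(\bar C)$ is spanned by cup products, and its image in $H^2(E)/N$ is the line $\Q\eta_1$. But the map $H^2(\bar C)\to H^2(E)/N$ is injective. Indeed, if $v^*\theta$ is the class of a divisor $\sum d_jE_j$, then this divisor is zero by Lemma \ref{lem:neg}, and $\theta=0$ because $v$ is surjective. So $\dim H^2(\bar C)=1$, which proves the claim.

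As $H^1(\bar C)$ has no part of weight zero, the normalization $C_1\to\bar C$ is a homeomorphism. So $v$ lifts to a morphism $v_1:E\to C_1$ with connected fibres. In the same way we obtain $v_2:E\to C_2$.

By the Leray spectral sequence, $v_i^*H^1(C_i,\Z)$ is saturated in $H^1(E,\Z)$. It therefore equals $S_i\cap H^1(E,\Z)=H^1(C,\Z)$. This defines isomorphisms $\psi_i:H^1(C,\Z)\to H^1(C_i,\Z)$. On $S_i$ the product $\mu$ is non-zero and factors through the intersection forms of both $C$ and $C_i$. These forms are thus proportional. Both are unimodular, so they agree up to sign.

Up to isomorphism, $v_1$ and $v_2$ are the only morphisms with connected fibres from $E$ onto a smooth curve of genus at least two. Indeed, let $v':E\to C'$ be one. By \eqref{eq:ann}, $v'^*H^1(C')$ lies in some $S_i$. The holomorphic forms pulled back by $v'$ then vanish along the fibres of $v_i$. So $v'$ factors through a finite map $C_i\to C'$, which has connected fibres and is an isomorphism.

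\medskip
\noindent{\bf Step 5.} We verify the hypotheses of Proposition \ref{prop:torelli}.

By construction, the line $\Q\psi(\omega)$ is the kernel of
$$(v_1,v_2)^*:H^2(C_1\times C_2)\longrightarrow H^2(E)/N .$$
It is a Hodge substructure of rank one. So the integral class $\psi(\omega)$ has type $(1,1)$ and is the class of a divisor.

Let $\sigma\in\Aut(\C/K)$. By the end of Step 4, the isomorphism \eqref{eq:galois} takes $v_1^\sigma,v_2^\sigma$ to $v_1,v_2$ in some order. Conjugation by $\sigma$ preserves the linear relations between first Chern classes of line bundles, as one sees in $\ell$-adic cohomology. So the pull-back of $\psi(\omega)^\sigma$ is a combination of the classes of the $\cO(E_j)|_E^\sigma$. By \eqref{eq:galois}, the line $\Q\psi(\omega)^\sigma$ is sent to $\Q\psi(\omega)$. Proposition \ref{prop:torelli} now gives \emph{i)}.

\medskip
\noindent{\bf Step 6.} We show that \emph{v)} implies \emph{i)}.

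Let $Y$ be the variety in \emph{v)}, and let $p:P\to C\times C$ be the projection. The map $p^*$ is injective, and is bijective on $H^1(\,\cdot\,,\Z)$. So \eqref{eq:ann} holds for $H=H^1(Y)$, and the $S_i$ are Hodge substructures as in Step 2. Step 4 applies with $E=Y$ and $N=0$. This time $\bar C$ is automatically smooth and irreducible, so Lemma \ref{lem:neg} is not needed. We obtain a morphism $v=(v_1,v_2):Y\to C_1\times C_2$ and isomorphisms $\psi_i$. Under the given ring isomorphism, $v^*\psi$ corresponds to $p^*$. By Poincar\'e duality the Gysin maps $v_*$ and $p_*$ correspond up to sign.

We have $H^2(P)=p^*H^2(C\times C)\oplus\Q h\oplus\Q e$, where $h$ comes from $\proj^1$ and $e$ is the exceptional divisor. Moreover
$$p_*h=1,\qquad p_*e=0,\qquad p_*(e^2)=-[D]=-\omega .$$
By the projection formula, the classes $p_*(xy)$ with $x,y\in H^2(P)\cap\ker p_*$ span $\Q\omega$. Hence the classes $v_*(xy)$ with $x,y\in H^2(Y)\cap\ker v_*$ span $\Q\psi(\omega)$.

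This exhibits $\Q\psi(\omega)$ as the image of a morphism of Hodge structures, so $\psi(\omega)$ is the class of a divisor. The same description holds in $\ell$-adic cohomology, where it commutes with conjugation. Since $Y^\sigma\simeq Y$ for $\sigma\in\Aut(\C/K)$, and the pair $\{v_1,v_2\}$ is intrinsic, Proposition \ref{prop:torelli} applies and gives \emph{i)}.
\end{proof}

\section{Which fields suffice?}\label{sec:fields}

We first show that the field $\overline\Q$ in \cite{Ro18} and \cite{PR20} cannot be made smaller, even for isolated singularities and smooth varieties.

\begin{corollary}
For a subfield $K\subset\C$ the following are equivalent:
\begin{enumerate}[label=\roman*)]
\item $K$ contains $\overline\Q$;
\item every isolated singularity is homeomorphic to a germ defined over $K$;
\item every isolated surface singularity in $\C^3$ is ambient homeomorphic to a germ defined over $K$;
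\item every smooth projective threefold is homeomorphic to a smooth projective variety defined over $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume \emph{i)}. Then \emph{ii)} and \emph{iii)} follow from \cite{Ro18}. For \emph{iv)}, spread the threefold out to a smooth family over a connected $\overline\Q$-variety and take a fibre over a $\overline\Q$-point.

If \emph{i)} fails, some Galois number field $k$ is not contained in $K$. Let $V$ be the set of conjugates of a primitive element of $k$. Then $V(K)=\emptyset$, and Theorems \ref{thm:surf} and \ref{thm:main} contradict each of \emph{ii)}, \emph{iii)}, \emph{iv)}.
\end{proof}

\begin{example}
For any number field $k$, the same choice of $V$ gives topological types that can be defined over $K$ exactly when $K$ contains a conjugate of $k$.

Selmer's curve $3x^3+4y^3+5=0$ has points over $\mathbb R$ and over every $\Q_p$, but none over $\Q$. It gives topological types that can be defined over $\mathbb R$ and over every $\Q_p$, however it is embedded in $\C$, but not over $\Q$.
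\end{example}

\begin{corollary}
An algorithm that decides whether a weighted graph is the minimal good resolution graph of an isolated singularity in $\C^3$ with rational coefficients would solve Hilbert's tenth problem over $\Q$.
\end{corollary}

\begin{proof}
Let $V$ be the zero set of a non-constant polynomial with integer coefficients. The type $\cT$ is constructed explicitly from this polynomial \cite[Section 5]{Ca15}. It determines $\cT'$ and the graph of the singularity of Theorem \ref{thm:surf}. By that theorem, the graph is realized over $\Q$ if and only if $V(\Q)\neq\emptyset$.
\end{proof}

A negative solution of Hilbert's tenth problem over $\Q$ is given in the recent preprint \cite{OA26}. Granting it, no such algorithm exists.

Theorem \ref{thm:surf} has a converse. Together, the two statements describe all the sets of fields over which a link can be realized in $\C^3$.

\begin{proposition}\label{prop:converse}
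Let $X\subset(\C^3,0)$ be an isolated surface singularity. There is a non-empty algebraic set $V$ over $\Q$ such that, for every $K$, the minimal good resolution graph of $X$ is that of an isolated singularity in $\C^3$ defined over $K$ if and only if $V(K)\neq\emptyset$.
\end{proposition}

\begin{proof}
Let $Y$ have the given graph, with resolution $\tilde Y$ and exceptional curve $E$. Choose an effective cycle $F$ such that $-F-K_{\tilde Y}$ is nef. The choice depends only on the graph. By the Grauert--Riemenschneider vanishing theorem, $p_g(Y)=h^1(\cO_F)$. The sheaf $\cO_F$ is filtered by line bundles on the components of $E$, with degrees read from the graph. So $p_g(Y)$ is bounded in terms of the graph. By Laufer's formula $1+\mu=12p_g+K_{\tilde Y}^2+\chi(E)$ \cite{Lau77}, the Milnor number of $Y$ is bounded by some $\mu_0$.

If $Y$ is defined over $K$, then so is its Weierstrass polynomial in generic rational coordinates. By finite determinacy we may replace this equation by its Taylor polynomial of degree $\mu_0+1$. The polynomials of degree at most $\mu_0+1$ that define an isolated singularity with the given graph form a constructible set, by generic simultaneous resolution and Noetherian induction. This set is invariant under $\Aut(\C)$, so it is a finite union of affine $\Q$-varieties. Let $V$ be their disjoint union.
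\end{proof}

The proof of the Main Theorem finds the curves $C_1$ and $C_2$ through the first cohomology of the link. We do not know whether this can be avoided.

\begin{xque}
Can the singularity $X$ in the Main Theorem be chosen, in some dimension, with a simply connected link?
\end{xque}

\end{document}
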